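\documentclass{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\usepackage[a4paper, total={5.3in, 8.3in}]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem*{remark*}{Remark}

\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Sat}{Sat}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\cd}{cd}
\newcommand{\eps}{\varepsilon}

\title{Optimal globally stable cylinders for all hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every hyperbolic group admits globally stable cylinders, which
answers a question of Rips and Sela \cite{RS}. For an infinite hyperbolic
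group, the least possible number of exceptional balls is the topological
dimension of the boundary.
\end{abstract}

\paragraph{Globally stable cylinders.}

Two sides of a geodesic triangle in a hyperbolic space stay close until they
reach the center of the triangle, but they may have no point in common other
than their vertex. While studying equations in hyperbolic groups, Rips and Sela
\cite{RS} proposed to thicken geodesics so that this closeness becomes
equality, except at a bounded number of places.

We use the formulation in \cite{LS}. Let $X$ be a geodesic hyperbolic space.
Balls and neighborhoods are closed. A \emph{choice of $\theta$-cylinders}
assigns to all $x,y\in X$ a set $C(x,y)$ which contains every geodesic $[x,y]$
and lies in the $\theta$-neighborhood of each of them. The choice is
\emph{globally stable} if, for some $k$ and $R$, it has the following two
properties.
\begin{enumerate}
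\item \emph{Inversion invariance:} $C(x,y)=C(y,x)$.
\item \emph{$(k,R)$-stability:} given $x,y,z\in X$, the set
\begin{equation}\label{eq:stability}\tag{$\ast$}
\big(C(x,y)\,\triangle\, C(x,z)\big)\cap B(x,\rho)
\end{equation}
can be covered by $k$ balls of radius $R$. Here
$\rho=(y.z)_x=\frac12(d(x,y)+d(x,z)-d(y,z))$, and $\triangle$ is the symmetric
difference.
\end{enumerate}
When a group $G$ acts on $X$, the choice is \emph{$G$-invariant} if
$C(gx,gy)=gC(x,y)$ for all $g\in G$. A hyperbolic group \emph{admits globally
stable cylinders} if it acts properly and cocompactly on a space with an
invariant globally stable choice of cylinders.

Rips and Sela constructed such cylinders, with $k=1$, for $C'(1/8)$ groups, and
asked whether they exist for every torsion-free hyperbolic group. Lazarovich
and Sageev \cite{LS} constructed them for finite-dimensional hyperbolic CAT(0)
cube complexes, and hence for cubulated hyperbolic groups. Petyt, Spriano and
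Zalloum \cite{PSZ} extended this to all residually finite hyperbolic groups,
using embeddings in products of quasitrees. That does not settle the question,
since a torsion-free hyperbolic group which is not residually finite has
recently been constructed \cite{OAI}.

We answer the question for all hyperbolic groups, with or without torsion, and
determine the best value of $k$.

\begin{theorem*}
Let $G$ be an infinite hyperbolic group acting properly and cocompactly by
isometries on a proper geodesic space $X$, and let $n=\dim\partial G$. Then $X$
has $G$-invariant globally stable cylinders which are $(n,R)$-stable for some
$R$. No choice of cylinders on $X$, invariant or not, is $(k,R)$-stable with
$k<n$.

In particular, every hyperbolic group admits globally stable cylinders.
\end{theorem*}

\begin{remark*}
If $G$ is torsion-free then $n=\cd G-1$ by \cite{BM}. So the bound $k=1$ of
Rips and Sela holds for every torsion-free hyperbolic group of cohomological
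dimension two, and fails in all higher dimensions. The passage from cylinders
to canonical representatives (see \cite{RS} and \cite[Corollary 2.1]{LKM}) now
applies to every torsion-free hyperbolic group. Our proof uses properness of
the action, so it does not recover the results of \cite{LS,PSZ} on locally
infinite spaces. It gives no estimate for $\theta$ or $R$.
\end{remark*}

A first candidate for $C(x,y)$ is the set of points from which $x$ and $y$ are
seen at visual distance greater than some threshold. Moving $y$ can change the
outcome of this test at many points. We hide these changes inside large balls
around a sparse set of ``markers'' along $[x,y]$, and arrange that moving $y$
affects at most $n$ markers, apart from those near the path along which $y$
moves. The sparseness of the markers takes the place of residual finiteness.

Several ingredients have earlier sources. The colored covers of the boundary
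come from Buyalo and Lebedeva \cite{BL}. Letting a set absorb much smaller sets
of the same color is a device used to build maps to products of trees
\cite{Bu,LaS}, and colored walls are also central to \cite{PSZ}. The
construction of markers follows the pattern of the tower lemma of Bonatti and
Crovisier \cite{BC} and of its extension by Gutman \cite[Theorem 6.1]{Gu}.
Related covers of the geodesic flow of a hyperbolic group appear in \cite{BLR}.

\paragraph{Preliminaries on visual metrics.}

Let $G$, $X$ and $n$ be as in the Theorem. We refer to \cite{BH,BS} for
standard facts on hyperbolic spaces, and write $O(1)$ for a quantity bounded in
terms of the action alone. The Gromov product extends to $X\cup\partial X$, and
for a suitable $\delta$ it satisfies
\begin{equation}\label{eq:hyp}
(a.b)_v\ge \min\{(a.e)_v,(e.b)_v\}-\delta .
\end{equation}
For $a\ne b$ we have $(a.b)_v=d(v,[a,b])+O(1)$, where $[a,b]$ is any geodesic
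segment, ray or line joining them. The identities
\begin{equation}\label{eq:identities}
\begin{gathered}
(a.u)_v+(a.v)_u=d(u,v),\\
(a.b)_u=(a.b)_v+d(u,v)-(a.u)_v-(b.u)_v
\end{gathered}
\end{equation}
hold in $X$, and hold up to $O(1)$ when $a$ or $b$ lies in $\partial X$.

Let $X_0$ be a compact set with $GX_0=X$. Only finitely many subgroups $H$
occur as stabilizers of points of $X_0$. For each of them choose $y_H\in X_0$
with stabilizer $H$, and let $Y$ be the union of the orbits $Gy_H$. Bounded
subsets of $Y$ are finite. Choose a point $x\in X_0$ in each orbit of $G$ in
$X$, and put $q(gx)=gy_{\Stab(x)}$. This defines an equivariant map $q:X\to Y$
with $d(x,q(x))=O(1)$.

The space $Z=Y\cup\partial X$ is compact, and $Y$ is dense in it. Fix $\eps>0$
with $e^{\eps\delta}\le2$. For $v\in Y$, let $d_v$ be the largest pseudometric
on $Z$ which is at most $e^{-\eps(a.b)_v}$ on every pair $a\neq b$. By
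\eqref{eq:hyp} and Frink's lemma \cite[Section 2.2]{BS},
\begin{equation}\label{eq:visual}
\tfrac14 e^{-\eps(a.b)_v}\le d_v(a,b)\le e^{-\eps(a.b)_v}
\qquad (a\ne b).
\end{equation}
Thus $d_v$ is a metric, and it induces the topology of $Z$. We have
$d_{gv}(ga,gb)=d_v(a,b)$ and $d_u\le e^{\eps d(u,v)}d_v$.

Because of torsion we use finite sets as base points. A \emph{site} is a
nonempty subset $P\subset Y$ of diameter at most $D$, where $D$ is fixed in the
next observation. There are finitely many orbits of sites, and each site has a
finite stabilizer. Put $d_P=\max_{v\in P}d_v$. This metric is invariant under
$\Stab(P)$, and is within a factor $e^{\eps D}$ of $d_v$ for each $v\in P$. We
write $B_P(a,r)$ and $\diam_P$ for its balls and diameters. The notation
$d(P,Q)$ means the least distance in $X$ between points of $P$ and $Q$.

\begin{observation}\label{obs:sites}
There are constants $D$ and $c>0$ with the following property. If a finite
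subgroup $F$ fixes $b\in\partial X$, and $a\in Z-\{b\}$, then there is a
sequence of $F$-invariant sites $P$ which converges to $b$ and satisfies
$d_P(a,b)>c$. Indeed, $G$ has finitely many conjugacy classes of finite
subgroups, so $F$ has an orbit $Fo$ of diameter $O(1)$. Then $F$ moves each
point $w$ of a ray $[o,b]$ by $O(1)$. If $w$ is far enough along the ray, it is
also within $O(1)$ of $[a,b]$, and we take $P=Fq(w)$.
\end{observation}

The \emph{$s$-components} of a subset of a metric space are the classes of
points that can be joined inside it by finite sequences with steps of length at
most $s$. Call a set \emph{$(s,t)$-colorable} if it is a union of $n+1$ sets
whose $s$-components have diameter at most $t$. Buyalo and Lebedeva \cite{BL}
proved that $\partial X$, with any visual metric, is doubling and has capacity
dimension $n$. The latter implies that there is $\lambda_0\ge1$ such that
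$\partial X$ is $(s,\lambda_0s)$-colorable for all $s>0$. We need an
equivariant version of this for $Z$. (See \cite{Ka} for an analogous statement
about asymptotic dimension.)

\begin{lemma}\label{lem:colors}
There is $\lambda\ge1$ such that for every $s>0$ there are partitions
$Z=Z_P^0\sqcup\dots\sqcup Z_P^n$, one for each site $P$, such that
$Z^i_{gP}=gZ^i_P$ and the $s$-components of $Z_P^i$ in the metric $d_P$ have
diameter at most $\lambda s$.
\end{lemma}

\begin{proof}
Since there are finitely many orbits of sites, it suffices to fix $P$ and find
a partition invariant under $F=\Stab(P)$. Let $m=|F|$, and let
$\pi:\partial X\to\partial X/F$ be the quotient map, with the quotient metric
on the target. We color $\partial X/F$, then $\partial X$, and then $Z$.

If $A$ is $(s,t)$-colorable and $A'$ is $(t+2s,t')$-colorable, then taking
unions color by color shows that $A\cup A'$ is $(s,t'+2t+2s)$-colorable. With
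$\mu=10\lambda_0$ and $t\ge s$, this gives the following rule.
\begin{equation}\label{eq:union}
\parbox{0.8\textwidth}{The union of an $(s,t)$-colorable set and a
$(3t,6\lambda_0t)$-colorable set is $(s,\mu t)$-colorable.}
\end{equation}
The quotient is doubling. Hence there is $J$ such that, for every $r>0$, it is
a union of $J$ sets whose $r$-components have diameter at most $r$. (Color a
maximal $r/2$-separated set so that points within $2r$ of each other receive
different colors, and take the $r/2$-balls around the points of each color.)
Put $\Lambda=12\mu^J$ and $r_j=\Lambda^js$. The $F$-invariant sets
\[
E_j=\{\xi\in\partial X \mid d_P(\xi,f\xi)\notin(r_j,r_{j+1}]
\text{ for all } f\in F\},\qquad 0\le j<m,
\]
cover $\partial X$, because $F$ has only $m-1$ nontrivial elements.

Let $A\subset\pi(E_j)$ have diameter at most $r_{j+1}/4$. Choose a lift of each
of its points so that the lifts have mutual distances at most $r_{j+1}/2$. For
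two lifts $\xi,\zeta$, let $f\in F$ minimize $d_P(\xi,f\zeta)$. Then
$d_P(\zeta,f\zeta)\le r_{j+1}$, and so $d_P(\zeta,f\zeta)\le r_j$. Thus lifting
increases distances by at most $r_j$, and $A$ is $(t,2\lambda_0t)$-colorable
for every $t\ge r_j$. It follows that $\pi(E_j)$ is a union of $J$ sets, each
of which is $(t,2\lambda_0t)$-colorable whenever $r_j\le t\le r_{j+1}/4$.

Suppose that $\pi(E_0\cup\dots\cup E_{j-1})$ is $(s,r_j)$-colorable, which is
vacuous for $j=0$. Adding these $J$ sets one at a time by \eqref{eq:union}
shows that $\pi(E_0\cup\dots\cup E_j)$ is $(s,r_{j+1})$-colorable. Hence
$\partial X/F$ is $(s,r_m)$-colorable. An $s$-component of the preimage of a
color lies in $m$ balls of radius $r_m$, so its diameter is at most
$\lambda_1s$, where $\lambda_1=m(2\Lambda^m+1)$. Thus for every $s$ the space
$\partial X$ is $(s,\lambda_1s)$-colorable by $F$-invariant sets.

Finally, let $v\in P$ and $y\in Y$. Some geodesic line passes within $O(1)$ of
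$y$, and one of its ends $\xi$ satisfies $(y.\xi)_v=d(v,y)+O(1)$. On the other
hand, $(y.z)_v\le d(v,y)$ for every $z$. By \eqref{eq:visual}, there is a
constant $\kappa$ such that $d_P(y,\partial X)\le\kappa\, d_P(y,z)$ for all
$z\in Z-\{y\}$. Take an invariant coloring of $\partial X$ at scale
$(2\kappa+1)s$, and replace each color by the union of the $\kappa s$-balls in
$Z$ around its points. The $s$-components now have diameter at most
$(\lambda_1+1)(2\kappa+1)s$. A point which is still uncovered is at distance
more than $s$ from every other point of $Z$, and we give it color $0$. Removing
from each color the earlier colors yields the partition.
\end{proof}

Henceforth fix $\lambda$ as in Lemma \ref{lem:colors}, and put
$\tau=1/(100\lambda)$. The next lemma compares the views from two distant sites
on the same geodesic.

\begin{lemma}\label{lem:order}
There is $L$ with the following property. Let $P,Q$ be sites with $d(P,Q)>L$,
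and let $a,b\in Z$ satisfy $d_P(a,b)\ge c$ and $d_Q(a,b)\ge c$. Then, possibly
after exchanging $P$ and $Q$:
\begin{enumerate}
\item[(i)] $d_P(b,b')\le\tau\, d_Q(b,b')$ for all $b'\in B_Q(b,c/2)$;
\item[(ii)] $d_Q(a,a')\le\tau\, d_P(a,a')$ for all $a'\in B_P(a,c/2)$;
\item[(iii)] $d(a',P)<d(a',Q)$ for all $a'\in B_P(a,c/2)\cap Y$.
\end{enumerate}
\end{lemma}

When (i)--(iii) hold we say that $P$ \emph{precedes} $Q$ along $(a,b)$.

\begin{proof}
Let $u\in P$ and $v\in Q$, and suppose that $d(u,v)$ is large. Both $(a.b)_u$
and $(a.b)_v$ are $O(1)$. By \eqref{eq:hyp}, one of $(a.v)_u$ and $(b.v)_u$ is
$O(1)$. In the second case $(b.u)_v$ is large by \eqref{eq:identities}, so
$(a.u)_v=O(1)$ by \eqref{eq:hyp}. Thus, after exchanging the sites if
necessary, $(a.v)_u=O(1)$ and $(a.u)_v$ is large.

If $b'\in B_Q(b,c/2)$ then $d_Q(a,b')\ge c/2$, so $(a.b')_v=O(1)$, and
\eqref{eq:hyp} forces $(b'.u)_v=O(1)$. This includes the case $b'=b$. For
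$b'\neq b$, \eqref{eq:identities} now gives $(b.b')_u=(b.b')_v+d(u,v)+O(1)$,
which proves (i). Since $(b.u)_v=O(1)$, we may repeat the argument with $(a,u)$
and $(b,v)$ exchanged. This gives (ii), and shows that $(a'.v)_u=O(1)$ for
$a'\in B_P(a,c/2)$. For $a'\in Y$ this means
$d(a',v)=d(a',u)+d(u,v)+O(1)$, which proves (iii).
\end{proof}

\paragraph{Marker systems.}

Fix $L$ as in Lemma \ref{lem:order}. A subset of $Z^2$ is \emph{symmetric} if
it is invariant under $(a,b)\mapsto(b,a)$. A \emph{marker system} is a family
$K=(K_P)$ of compact, symmetric, possibly empty subsets of $Z^2$, indexed by
the sites, such that:
\begin{enumerate}
\item[(M1)] $K_{gP}=gK_P$ for all $g\in G$;
\item[(M2)] $d_P(a,b)>c$ for all $(a,b)\in K_P$;
\item[(M3)] $K_P\cap K_Q=\emptyset$ whenever $P\ne Q$ and $d(P,Q)\le L$.
\end{enumerate}
So the sites $P$ with $(a,b)\in K_P$ lie near $[a,b]$ and are far from each
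other. Let $K_P(r)$ be the $r$-neighborhood of $K_P$, where $Z^2$ carries the
maximum of the two $d_P$-distances. There are finitely many orbits of pairs of
sites with $d(P,Q)\le L$. Hence $K(r)=(K_P(r))$ is a marker system for all
small $r>0$.

We say that a set $U$ \emph{splits} a set $S$ if $S$ meets both $U$ and its
complement. The main step of the proof is to enlarge a marker system so that
few of its members split any given small set.

\begin{proposition}\label{prop:stabilize}
For every marker system $K$ there are $\sigma>0$ and symmetric sets
$U_P\subset Z^2$, with $U_{gP}=gU_P$ and $K_P\subset\Int U_P$, such that:
\begin{enumerate}
\item[(a)] the closures $\overline{U_P}$ form a marker system;
\item[(b)] for all $a\in Z$ and $S\subset Z$, there are at most $n$ sites $P$
such that $\diam_PS\le\sigma$ and $U_P$ splits $\{a'\}\times S$ for some
$a'\in B_P(a,\sigma)$.
\end{enumerate}
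\end{proposition}

\begin{proof}
Choose $r>0$ such that $12r\le c$ and $K(12r)$ is a marker system. Put
$s=r/\lambda$ and $\sigma=s/10$, and take the partitions of Lemma
\ref{lem:colors} at scale $s$. A \emph{cell} of $P$ of \emph{color} $i$ is an
$s$-component $A$ of $Z_P^i$. We regard the site and the color as part of the
data of a cell. Let $A^+$ and $A^{++}$ be the $s/4$- and $s/2$-neighborhoods of
$A$ in the metric $d_P$. Then $\diam_PA\le r$ and $\diam_PA^{++}\le2r$. If
$A_0,A_1$ are distinct cells with the same site and color, then
$A_0^{++}\cap A_1^+=\emptyset$.

Fix $a\in Y$ for the moment. A cell $A$ of $P$ is \emph{active at $a$} if
$\{a\}\times A$ meets $K_P(10r)$. In that case
$\{a\}\times A^{++}\subset K_P(12r)$, and we call $d(a,P)$ the \emph{height} of
$A$. A \emph{chain} is a finite sequence of cells $A_j$ of one color, all
active at $a$, in which consecutive sets $A_j^+$ intersect.

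\begin{claim}\label{claim:chain}
Let $A_0,\dots,A_m$ be a chain of distinct cells in which $A_0$ has the least
height, and let $P$ be the site of $A_0$. Then $A_1^+\cup\dots\cup A_m^+$ has
$d_P$-diameter at most $s/10$, and is therefore contained in $A_0^{++}$.
\end{claim}

\begin{proof}
We use induction on $m$, the case $m=0$ being vacuous. Let $A_l$ have the least
height among $A_1,\dots,A_m$, and let $Q$ be its site. By induction
$A_{l-1}^+\subset A_0^{++}$, so there is a point $b\in A_l^+\cap A_0^{++}$. It
follows that $P\ne Q$ and that $(a,b)\in K_P(12r)\cap K_Q(12r)$. By (M2) and
(M3), Lemma \ref{lem:order} applies. Since $d(a,P)\le d(a,Q)$, part (iii) shows
that it is $P$ which precedes $Q$ along $(a,b)$.

Applying the induction hypothesis to the chains $A_l,\dots,A_m$ and
$A_l,\dots,A_1$, and then Lemma \ref{lem:order}(i), we get
\[
A_1^+\cup\dots\cup A_m^+\subset A_l^{++}\subset B_Q(b,2r)
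\subset B_P(b,2\tau r)=B_P(b,s/50).
\]
This bounds the diameter. The union meets $A_0^+$, so it lies in $A_0^{++}$.
\end{proof}

Let $A$ be a cell of $P$ which is active at $a$. Its \emph{saturation}
$\Sat_a(A)$ is the union of $A$ and all the sets $A_1^+\cup\dots\cup A_m^+$,
where $A_1,\dots,A_m$ is a chain of cells of the same color as $A$, each of
height greater than that of $A$, and $A_1^+$ meets $A$. Chains without
repetitions give the same union, and Claim \ref{claim:chain} applies to
$A,A_1,\dots,A_m$ for such a chain. This gives the first of the following
properties. The second is immediate from the definition.
\begin{enumerate}
\item[(S1)] $\Sat_a(A)$ contains $A$ and lies in its $s/10$-neighborhood in
$d_P$.
\item[(S2)] If $A'$ is active at $a$, has the same color as $A$, and has
greater height, then $\Sat_a(A)$ does not split $(A')^+$.
\end{enumerate}

We now define $U_P$. Let $(a,b)\in Y^2\cap K_P(r)$. Let $V^0$ be the union of
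the cells of $P$ which meet $B_P(b,r)$, and put
\begin{equation}\label{eq:V}
V_P(a,b)=V^0\cup\bigcup_A\Sat_a(A),
\end{equation}
where $A$ ranges over the cells of $P$ of \emph{nonzero} color with
$d_P(A,V^0)\le s$. These cells lie in $B_P(b,4r)$, so they are active at $a$.
We have $B_P(b,r)\subset V_P(a,b)\subset B_P(b,5r)$. Define
\[
U_P=\bigcup_{(a,b)\in Y^2\cap K_P(r)}V_P(b,a)\times V_P(a,b).
\]
These sets are symmetric and equivariant. Since $Y$ is dense in $Z$, we have
$K_P(r/2)\subset U_P\subset K_P(6r)$. Hence $K_P\subset\Int U_P$, and (a)
holds.

The next claim says that color $0$ causes no splitting of its own. This is why
the bound in (b) is $n$ and not $n+1$.

\begin{claim}\label{claim:color}
If $\diam_PS\le\sigma$ and $V_P(a,b)$ splits $S$, then one of the sets
$\Sat_a(A)$ in \eqref{eq:V} splits $S$. For this cell, $S\subset A^+$.
\end{claim}

\begin{proof}
Take $z\in S\cap V_P(a,b)$ and $z'\in S-V_P(a,b)$. If $z$ lies in one of the
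saturations, that saturation splits $S$. Otherwise $z\in V^0$. The cells of $P$
containing $z$ and $z'$ are then both within $s$ of $V^0$. Neither point lies
in any of the saturations, so both cells have color $0$. As $d_P(z,z')\le s$,
the two cells coincide, and $z'\in V^0$, a contradiction. The last assertion
follows from (S1), since $s/10+\sigma\le s/4$.
\end{proof}

To prove (b), fix $a\in Z$ and $S\subset Z$, and let $P$ and $a'$ be as in its
statement. There is a pair $(a_P,b_P)\in Y^2\cap K_P(r)$ such that
$a'\in V_P(b_P,a_P)$ and $V_P(a_P,b_P)$ splits $S$. Consequently
\[
d_P(a,a_P)\le 6r,\qquad S\subset B_P(b_P,6r),\qquad
\{a\}\times S\subset K_P(7r).
\]
By Claim \ref{claim:color}, there is a cell $A_P$ of $P$, with color in
$\{1,\dots,n\}$, such that $\Sat_{a_P}(A_P)$ splits $S$ and $S\subset A_P^+$.
It suffices to show that different sites give different colors.

Suppose that $A_P$ and $A_Q$ have the same color, where $P\ne Q$. Pick
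$z\in S$. Then $(a,z)\in K_P(7r)\cap K_Q(7r)$, so by (M2), (M3) and Lemma
\ref{lem:order} we may assume that $P$ precedes $Q$ along $(a,z)$. Since
$d_P(a,a_P)\le6r\le c/2$, parts (ii) and (iii) of that lemma give
\[
d_Q(a,a_P)\le r\qquad\text{and}\qquad d(a_P,P)<d(a_P,Q).
\]
Thus $(a_P,z)\in K_Q(8r)$. As $z\in A_Q^+$, the cell $A_Q$ is active at $a_P$,
and its height there is greater than that of $A_P$. By (S2), $\Sat_{a_P}(A_P)$
does not split $A_Q^+$. But it splits the subset $S$ of $A_Q^+$, a
contradiction.
\end{proof}

\begin{observation}\label{obs:boundary}
Each point $(a,b)\in Z^2$ lies in the boundary of at most $2n$ of the sets
$U_P$, and hence of at most $2n$ of their closures. Otherwise, take $2n+1$ such
sites, and choose neighborhoods $S'$ of $a$ and $S$ of $b$ which have diameter
at most $\sigma$ for each of them. Each of these sets $U_P$ splits
$S'\times S$, so it splits some $\{a'\}\times S$ with $a'\in S'$ or some
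$S'\times\{b'\}$ with $b'\in S$. By (b) and symmetry, each alternative occurs
for at most $n$ sites.
\end{observation}

This observation lets us build marker systems one piece at a time. Call a pair
$(a,b)\in Z^2$ \emph{aperiodic} if $a\ne b$, at least one of the two points is
in $\partial X$, and the stabilizer of the set $\{a,b\}$ is finite.

\begin{lemma}\label{lem:markers}
For every compact set $\Sigma$ of aperiodic pairs there is a marker system $K$
with $\Sigma\subset\bigcup_PK_P$.
\end{lemma}

\begin{proof}
We show that each aperiodic pair $(a,b)$ has a neighborhood $W$ such that every
marker system can be enlarged to one which covers $W$. The lemma then follows
by compactness, starting from the empty system.

By symmetry we may assume that $b\in\partial X$. Let $E$ be the stabilizer of
$\{a,b\}$, and let $F\le E$ be the subgroup fixing $b$. By Observation
\ref{obs:sites}, there are $F$-invariant sites $P_0,\dots,P_{2n}$ with
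$d_{P_j}(a,b)>c$ such that
\begin{equation}\label{eq:spread}
d(P_i,P_j)>2L+D\quad(i\ne j),\qquad
d(gP_i,P_j)>L\quad(g\in E-F,\ \text{all } i,j).
\end{equation}
The second condition holds once all the sites are close enough to $b$, because
the elements of $E-F$ take $b$ to $a$. Only finitely many $g\in G-E$ satisfy
$d(gP_i,P_j)\le L$ for some $i,j$. Choose a compact symmetric neighborhood $W$
of $(a,b)$ such that $gW\cap W=\emptyset$ for each of these elements, and such
that $d_{P_j}(a',b')>c$ for all $(a',b')\in W$ and all $j$.

Let $K$ be a marker system. After enlarging it by Proposition
\ref{prop:stabilize}, we may assume by Observation \ref{obs:boundary} that each
point lies in the boundary of at most $2n$ of the sets $K_P$. Consider the
compact symmetric sets
\[
W'=W-\bigcup_P\Int K_P,\qquad T_j=\bigcup_{d(P,P_j)\le L}K_P
\qquad(0\le j\le 2n).
\]
A point of $W'$ lies in at most $2n$ of the sets $K_P$. By \eqref{eq:spread},
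each site is within $L$ of at most one $P_j$. So every point of $W'$ misses
some $T_j$, and we can cover $W'$ by compact symmetric sets
$W_j\subset W'-T_j$. Put
\[
K'_P=K_P\cup\bigcup\{gW_j\mid g\in G,\ 0\le j\le 2n,\ gP_j=P\}.
\]
This is a finite union. The family $K'$ covers $W$ and satisfies (M1) and (M2).

To check (M3), let $P\ne Q$ and $d(P,Q)\le L$. If $P=gP_i$ then
$K_Q\subset gT_i$, so $K_Q$ is disjoint from $gW_i$. The same holds with $P$
and $Q$ exchanged. It remains to consider the case in which $P=gP_i$,
$Q=g'P_j$ and $gW_i$ meets $g'W_j$. Then $h=(g')^{-1}g$ satisfies
$d(hP_i,P_j)\le L$ and $hW\cap W\ne\emptyset$, so $h\in E$. Now
\eqref{eq:spread} gives $h\in F$, hence $hP_i=P_i$, and then $i=j$. Thus $P=Q$,
a contradiction.
\end{proof}

\begin{proof}[Proof of the Theorem]
The lower bound on $k$ is Proposition \ref{prop:lower} below. Here we construct
the cylinders.

Only countably many pairs $a\ne b$ in $Z$ fail to be aperiodic. Indeed, $Y^2$
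is countable, every infinite subgroup of $G$ contains an element of infinite
order, and such an element has exactly two fixed points in $Z$. We can
therefore choose $t>0$ which differs from $d_v(a,b)$ for all these pairs and
all $v\in Y$. By \eqref{eq:visual}, we can take $t$ so small that
$d_{q(w)}(a,b)>t$ whenever $a\ne b$ are in $Y$ and $w\in[a,b]$.

Let $\Sigma$ be the union of the sets $\{(a,b)\in Z^2\mid d_v(a,b)=t\}$, where
$v$ ranges over a finite set of orbit representatives in $Y$. This is a compact
set of aperiodic pairs. Apply Lemma \ref{lem:markers}, and then Proposition
\ref{prop:stabilize}, to obtain $\sigma$ and sets $U_P$. The interiors of
finitely many of these sets cover $\Sigma$. By compactness and equivariance,
there are $\eta>0$ and $R_0$ such that for all $v\in Y$ and $a,b\in Z$,
\begin{equation}\label{eq:hide}
|d_v(a,b)-t|\le\eta\ \Longrightarrow\
(a,b)\in U_P\text{ for some $P$ with }d(v,P)\le R_0 .
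\end{equation}
For distinct $a,b\in Y$, define
\[
M(a,b)=\{v\in Y\mid d_v(a,b)>t\}\ \cup
\bigcup_{P\,:\,(a,b)\in U_P}\{v\in Y\mid d(v,P)\le R_0\},
\]
and put $M(a,a)=\{a\}$. This assignment is equivariant and symmetric. By
\eqref{eq:visual}, (M2) and the choice of $t$, there is $\theta_0$ such that
$M(a,b)$ is within Hausdorff distance $\theta_0$ of every geodesic $[a,b]$. In
particular $M(a,b)$ is finite. Choose $T\ge\theta_0$ so large that, for
$v,b,b'\in Y$, the inequality $d(v,[b,b'])>T$ implies that $d_v(b,b')\le\eta$
and that $d_P(b,b')\le\sigma$ for all $P$ with $d(v,P)\le R_0$.

\begin{claim}\label{claim:core}
For all $a,b,b'\in Y$, the points of $M(a,b)\,\triangle\,M(a,b')$ at distance
more than $T$ from $[b,b']$ can be covered by $n$ balls of radius $R_0+D$.
\end{claim}

\begin{proof}
If $a\in\{b,b'\}$ there are no such points, so assume otherwise. Let $v$ be
such a point, say $v\in M(a,b)-M(a,b')$. Then $d_v(a,b')\le t$. If we had
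$d_v(a,b)>t$, then $d_v(a,b')\ge t-\eta$, and \eqref{eq:hide} would put $v$ in
$M(a,b')$. So there is a site $P$ with $d(v,P)\le R_0$ and $(a,b)\in U_P$.
Since $v\notin M(a,b')$, we have $(a,b')\notin U_P$. Thus $U_P$ splits
$\{a\}\times\{b,b'\}$, and $d_P(b,b')\le\sigma$. This conclusion is symmetric
in $b$ and $b'$, and by Proposition \ref{prop:stabilize}(b) it holds for at
most $n$ sites.
\end{proof}

From now on $O(1)$ may depend on all the choices made so far. Let $\theta$ be
large compared with these constants, and for $x,y\in X$ define
\[
C(x,y)=N_\theta\big(M(q(x),q(y))\big).
\]
The set $M(q(x),q(y))$ is within Hausdorff distance $O(1)$ of every geodesic
$[x,y]$. So $C$ is a choice of $(\theta+O(1))$-cylinders. It is $G$-invariant
and inversion invariant.

Let $w$ be a point of the set \eqref{eq:stability}, say $w\in C(x,y)-C(x,z)$.
There is $v\in M(q(x),q(y))$ with $d(v,w)\le\theta$, and necessarily
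$v\notin M(q(x),q(z))$. We show that $d(v,[q(y),q(z)])>T$. By Claim
\ref{claim:core}, this places $w$ in one of $n$ balls of radius
$R=R_0+D+\theta$ which depend only on $x,y,z$, and finishes the proof.

Suppose not. Then $v$ is within $O(1)$ of both $[x,y]$ and $[y,z]$. Hence
$d(x,v)\ge\rho-O(1)$, and
\[
d(z,v)-d(x,v)=d(y,z)-d(x,y)+O(1)=d(x,z)-2\rho+O(1).
\]
In its four-point form, \eqref{eq:hyp} reads
\[
d(w,z)+d(x,v)\le\max\{d(w,x)+d(z,v),\ d(w,v)+d(x,z)\}+2\delta .
\]
Since $d(w,x)\le\rho$ and $d(w,v)\le\theta$, either term of the maximum gives
$d(w,z)\le d(x,z)-\rho+\theta+O(1)$. Therefore $(x.z)_w\le\theta/2+O(1)$, and
$w$ is within $\theta/2+O(1)$ of $M(q(x),q(z))$. For large $\theta$ this
contradicts $w\notin C(x,z)$.
\end{proof}

\paragraph{The number of exceptional balls.}

It remains to show that fewer than $n$ balls never suffice. No group action is
needed for this. We use two classical facts about compact metric spaces
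\cite{En}: the covering dimension equals the small inductive dimension, and the
dimension of a finite union of closed sets is the largest of their dimensions.

\begin{proposition}\label{prop:lower}
If a proper geodesic hyperbolic space $X$ has a $(k,R)$-stable choice of
$\theta$-cylinders, then $\dim\partial X\le k$.
\end{proposition}

\begin{proof}
Fix $o\in X$ and a maximal $1$-separated set $Y\subset X$. For an integer $j$
and a point $y\in X$ with $d(o,y)\ge j\geq 0$, define the \emph{label}
\[
\ell_j(y)=\{v\in Y\mid |d(o,v)-j|\le1\text{ and }B(v,1)\text{ meets }C(o,y)\}.
\]
Labels are nonempty, and for each $j$ there are finitely many of them. They
have the following two properties.
\begin{enumerate}
\item[(L1)] If $\ell_j(y)=\ell_j(z)$, then $(y.z)_o\ge j-2\theta-3$. Indeed,
$[o,y]$ and $[o,z]$ both pass within $\theta+1$ of a point of the common label.
\item[(L2)] If $\ell_j(y)\ne\ell_j(z)$, then $C(o,y)\,\triangle\,C(o,z)$
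contains a point whose distance from $o$ lies in $[j-2,j+2]$.
\end{enumerate}

Assume that $\dim\partial X\ge k+1$. We construct integers
$j_1<\dots<j_{k+1}$, with gaps greater than $2R+4$, and for $0\le i\le k+1$ a
closed set $\Xi_i\subset\partial X$ and sets $A_i,A'_i\subset X$, such that:
\begin{itemize}
\item $\dim\Xi_i\ge k+1-i$;
\item $\Xi_i\subset\overline{A_i}\cap\overline{A'_i}$, the closures being taken
in $X\cup\partial X$;
\item $\ell_{j_m}(y)$ and $\ell_{j_m}(z)$ are defined and distinct for all
$y\in A_i$, $z\in A'_i$ and $1\le m\le i$.
\end{itemize}
Start with $\Xi_0=\partial X$ and $A_0=A'_0=X$, and suppose that stage $i\le k$
is complete. Given $j$, let $A(\alpha)$ and $A'(\alpha)$ be the sets of points
of $A_i$ and of $A'_i$ at which $\ell_j$ is defined and equal to $\alpha$. The
finitely many closed sets $\Xi(\alpha)=\Xi_i\cap\overline{A(\alpha)}$ cover
$\Xi_i$. By (L1), their visual diameters tend to $0$ uniformly as $j\to\infty$.
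Put
\[
\Xi'=\bigcup_{\alpha\ne\beta}\Xi(\alpha)\cap\overline{A'(\beta)} .
\]
The sets $\overline{A'(\beta)}$ also cover $\Xi_i$. So a point which lies in
$\Xi(\alpha)$ for two different labels $\alpha$ lies in $\Xi'$.

For $\xi\in\Xi_i$, remove from $\Xi_i$ those sets $\Xi(\alpha)$ which do not
contain $\xi$. What remains is an open neighborhood of $\xi$ in $\Xi_i$,
contained in the union of the sets $\Xi(\alpha)$ which do contain $\xi$. Its
diameter is therefore small when $j$ is large. Each point of its boundary lies
in a set $\Xi(\alpha)$ of each kind, and hence in $\Xi'$. If
$\dim\Xi'\le k-1-i$ held for arbitrarily large $j$, we would conclude that
$\dim\Xi_i\le k-i$, which is false. So $\dim\Xi'\ge k-i$ for all large $j$.
Take such a value as $j_{i+1}$. For some $\alpha\ne\beta$, the set
$\Xi_{i+1}=\Xi(\alpha)\cap\overline{A'(\beta)}$ has dimension at least $k-i$.
Put $A_{i+1}=A(\alpha)$ and $A'_{i+1}=A'(\beta)$. This completes the
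construction.

The set $\Xi_{k+1}$ is nonempty. Choose $y\in A_{k+1}$ and $z\in A'_{k+1}$ so
close to one of its points that $\rho=(y.z)_o\ge j_{k+1}+2$. By (L2), the set
$(C(o,y)\,\triangle\,C(o,z))\cap B(o,\rho)$ contains $k+1$ points at mutual
distances greater than $2R$. It cannot be covered by $k$ balls of radius $R$, a
contradiction.
\end{proof}

\end{document}
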